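# Bootstrap Consistency Implies Asymptotic Normality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if Efron's bootstrap consistently estimates the distribution of an estimator computed from i.i.d. data, then the estimator is asymptotically normal. The estimator need only be measurable. No rate, limit law, moment or smoothness condition is imposed, and the sample space and the distribution of the data may change with the sample size. Such a converse was known for linear statistics and for directionally differentiable functions of asymptotically Gaussian estimators. Our proof adapts the change of measure argument that Fang and Santos used in the latter case. It also shows that the usual rate condition for the $m$ out of $n$ bootstrap is necessary whenever the limit is not normal, and that Efron's bootstrap distribution for the Grenander estimator has no limit in probability.

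## 1 Introduction

The bootstrap of Efron (1979) can be applied to any estimator, and its definition makes no reference to the normal distribution. Its successes are nevertheless concentrated on asymptotically normal estimators. It fails for sample extremes and degenerate U-statistics (Bickel and Freedman, 1981), heavy tailed means (Athreya, 1987), parameters on a boundary (Andrews, 2000), and cube root estimators (Abrevaya and Huang, 2005; Kosorok, 2008). Each of these has a non-normal limit, and each failure was established by a calculation tailored to the estimator.

This record has produced the rule of thumb that the bootstrap works only when the limit is normal. Mammen (1992) proved the rule for linear statistics. To our knowledge, whether it holds for arbitrary estimators has remained open. We show that it does. Let $\hat\theta_n$ be any real statistic of an i.i.d. sample $X$, let $\hat\theta_n^*$ be its bootstrap version, and let $\theta_n$ be any constants. If
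$$\sup_{t}\big|P(\hat\theta_n^*-\hat\theta_n\le t\mid X)-P(\hat\theta_n-\theta_n\le t)\big|=o_p(1),\tag{1}$$
then the Kolmogorov distance from the law of $\hat\theta_n$ to the family of normal laws tends to zero.

Our starting point is an idea of Fang and Santos (2019). They study $\phi(\hat\theta_n)$, where $\hat\theta_n$ is asymptotically Gaussian and $\phi$ is directionally differentiable. Consistency forces the bootstrap law to stay fixed when the data are perturbed. The Cameron–Martin theorem expresses the perturbation as a likelihood ratio, and differentiating the resulting identity shows that the derivative of $\phi$ is linear. They point to related arguments of van der Vaart (1991) and Hirano and Porter (2012).

A general estimator comes with neither a Gaussian process nor a derivative. However, a resample omits a positive fraction of the data, so deleting an observation is an exact change of measure for the resample. We use this in place of the Cameron–Martin theorem. It shows first that the limit of the estimator has all exponential moments. Under (1) the bootstrap limit inherits them, and we can then tilt the resample by arbitrarily large exponential factors. Positivity of the tilted measures forces the first and second differences of the estimator to vanish in suitable norms, which yields normality.

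Among earlier results, the closest are the necessary conditions of Giné and Zinn (1989) for the mean, those of Mammen (1992), and Corollary 3.1 of Fang and Santos (2019). Dümbgen (1993) obtained the bootstrap limit for directionally differentiable functions, and Beran (1997) related the parametric bootstrap to regularity. Austern and Syrgkanis (2020) describe bootstrap limits beyond the normal case, under stability conditions on the statistic. Work on irregular estimators has mainly sought modified schemes that restore consistency; see Cattaneo, Jansson and Nagasawa (2020) and Tran, Ye, Ding and Han (2026). Two of our tools have known antecedents. The positivity step is a discrete form of the semi-log-convexity of Gaussian smoothing, as used by Eldan and Lee (2018). The last step follows the method of second order Poincaré inequalities of Chatterjee (2009) and Last, Peccati and Schulte (2016).

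Section 2 gives the setup and the change of measure, Section 3 the main results, and Section 4 the application to the Grenander estimator. The proofs follow in two appendices.

## 2 Setup and Background

### 2.1 General Setup

We write $\mathcal L(\cdot)$ for a law, $\mathcal L(\cdot\mid X)$ for a conditional law, and $d_K$ for the Kolmogorov distance. Point masses count as normal laws. A law $\nu$ on $\mathbf R$ is *light tailed* if $\int e^{\lambda|x|}d\nu(x)<\infty$ for every $\lambda>0$. Convergence in probability of random laws refers to the bounded Lipschitz metric.

**Assumption 2.1.** (i) For each $n$, $X=(X_1,\dots,X_n)$ is an i.i.d. sample from a law $P_n$ on a measurable space that may depend on $n$; (ii) $\hat\theta_n$ is a real measurable function of $X$.

**Assumption 2.2.** There are $\gamma<1$, integers $k_n\le\gamma n$ and real measurable functions $g_n$ such that, with probability tending to one,
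$$\hat\theta_n^*=g_n(X_{\pi(1)},\dots,X_{\pi(k_n)},U).$$
Here $\pi$ is a uniform random permutation of $\{1,\dots,n\}$, $U$ is an auxiliary random element, and $X,\pi,U$ are independent.

Assumption 2.1 allows triangular arrays and growing dimension. Assumption 2.2 says that the resampled statistic ignores a random positive fraction of the sample. It requires no relation between $g_n$ and $\hat\theta_n$.

#### 2.1.1 Examples

**Example 2.1 (Sampling with Replacement).** Let $I_1,\dots,I_m$ be i.i.d. uniform on $\{1,\dots,n\}$, with $m\le cn$, and let $\hat\theta_n^*$ be a function of $(X_{I_1},\dots,X_{I_m})$. Efron's bootstrap has $m=n$. Let $\pi$ list the distinct indices in order of first appearance, followed by the others in random order. Put $U=(\pi^{-1}(I_l))_{l\le m}$. By invariance under relabeling, $\pi$ is uniform and independent of $U$. The number of distinct indices has mean $n\{1-(1-1/n)^m\}$ and variance at most $n$. Hence Assumption 2.2 holds for any $\gamma\in(1-e^{-c},1)$. ∎

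**Example 2.2 (Subsampling).** A statistic of $m\le\gamma n$ observations drawn without replacement satisfies Assumption 2.2 directly. ∎

### 2.2 Deletion as a Change of Measure

A *configuration* is an unordered finite collection $\eta=(x_1,\dots,x_N)$ of points, with repetitions allowed. For $C\subseteq\{1,\dots,N\}$, let $\eta\setminus C$ be the configuration with the points indexed by $C$ deleted. For a function $F$ of configurations, define
$$\Delta_BF(\eta)=\sum_{C\subseteq B}(-1)^{|B\setminus C|}F(\eta\setminus C).$$
We write $\Delta_i$ and $\Delta_{ij}$ when $B=\{i\}$ and $B=\{i,j\}$.

Let $\rho\in(0,1)$ and $q=1-\rho$. A *$\rho$-thinning* $\xi$ of $\eta$ keeps each point independently with probability $\rho$. With $E_\eta$ denoting expectation over the thinning, put
$$R_\rho h(\eta)=E_\eta[h(\xi)],\qquad \omega_i=q^{-1}1\{i\text{ is removed}\}-1.$$

**Lemma 2.1.** If $F=R_\rho h$, then for every configuration $\eta$,
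$$F(\eta\setminus C)=E_\eta\Big[h(\xi)\prod_{i\in C}(1+\omega_i)\Big],\qquad \Delta_BF(\eta)=E_\eta\Big[h(\xi)\prod_{i\in B}\omega_i\Big],\tag{2}$$
$$\sum_B(q/\rho)^{|B|}\{\Delta_BF(\eta)\}^2=R_\rho(h^2)(\eta).\tag{3}$$

The first identity in (2) is our substitute for the Cameron–Martin formula. It turns a perturbation of the data into a likelihood ratio and asks nothing of $h$.

## 3 The Bootstrap

### 3.1 Necessity of Normality

Our main result also allows the bootstrap root to be rescaled. Condition (1) is the case $\kappa_n=1$.

**Theorem 3.1.** Let Assumptions 2.1 and 2.2 hold, and let $\theta_n$ and $\kappa_n$ be constants with $\inf_n\kappa_n>0$. If
$$d_K\Big(\mathcal L\big(\kappa_n\{\hat\theta_n^*-\hat\theta_n\}\mid X\big),\ \mathcal L(\hat\theta_n-\theta_n)\Big)=o_p(1),\tag{4}$$
then there are $\mu_n\in\mathbf R$ and $\sigma_n\ge0$ such that $d_K\big(\mathcal L(\hat\theta_n),N(\mu_n,\sigma_n^2)\big)\to0$.

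Thus bootstrap failure can be read off the sampling distribution alone. We derive Theorem 3.1 from a statement in which the sampling and bootstrap limits may differ.

**Theorem 3.2.** Let Assumptions 2.1 and 2.2 hold. Suppose that, for constants $r_n>0$ and $\theta_n$ and nonrandom laws $\nu$ and $\beta$,
$$\mathcal L(r_n\{\hat\theta_n-\theta_n\})\to\nu,\qquad \mathcal L(r_n\{\hat\theta_n^*-\hat\theta_n\}\mid X)\stackrel{p}{\to}\beta.$$
Then: (i) $\nu$ is light tailed; (ii) if $\beta$ is light tailed, then $\nu$ is normal. In particular, $\beta=\nu$ implies that $\nu$ is normal.

Part (ii) is easiest to understand in a Gaussian analogue, which serves only as motivation. Let $Z$ be a standard normal vector, and suppose $S(x+Z)-T(x)$ has law $\beta$ for every $x$. Then $E[e^{\lambda S(x+Z)}]$ is proportional to $e^{\lambda T(x)}$. By the Cameron–Martin formula, the Hessian of its logarithm is a covariance matrix minus the identity. Hence $\lambda\nabla^2T\succeq-I$ for every real $\lambda$, and $\nabla^2T=0$. The proof obtains an approximate version of this conclusion, in operator norm, from a hypothesis that holds only in probability.

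**Corollary 3.1.** Let Assumptions 2.1 and 2.2 hold with statistics taking values in a separable Banach space. If $r_n\{\hat\theta_n-\theta_n\}$ converges in law to $\mathbb G$ and $\mathcal L(r_n\{\hat\theta_n^*-\hat\theta_n\}\mid X)\stackrel{p}{\to}\mathcal L(\mathbb G)$, then $\mathbb G$ is Gaussian.

**Remark 3.1.** For i.i.d. data, Efron's bootstrap and measurable statistics, Corollary 3.1 removes from the corresponding corollary of Fang and Santos (2019) both the differentiability assumption and the underlying Gaussian estimator. Their result covers dependent data and other weighting schemes, which ours does not. ∎

**Remark 3.2.** Asymptotic normality is not sufficient for consistency (Abadie and Imbens, 2008). Our results concern roots of the form $\hat\theta_n^*-\hat\theta_n$ with nonrandom scaling, and we make no claim about general studentized roots. ∎

The tail condition in Theorem 3.2(ii) cannot be removed, so the agreement of the two limits plays a real part in Theorem 3.1.

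**Proposition 3.1.** There is a statistic $\hat\theta_n$ of i.i.d. uniform observations that converges in law to $e^{-N}/2$, with $N$ Poisson of mean one, while under Efron's bootstrap $\mathcal L(\hat\theta_n^*-\hat\theta_n\mid X)$ converges in probability to the standard Cauchy law.

### 3.2 Examples Revisited

**Example 2.1 (cont.)** Consider the largest eigenvalue of the sample second moment matrix of $n$ standard normal vectors whose dimension is proportional to $n$. It has a Tracy–Widom limit (Johnstone, 2001). By Theorem 3.1 and convergence of types, (1) fails for every choice of $\theta_n$, so no nonrandom bias correction repairs the bootstrap. The same holds for every estimator with a non-normal limit. ∎

**Examples 2.1 and 2.2 (cont.)** Subsampling and the $m$ out of $n$ bootstrap are usually justified under conditions that include $r_m/r_n\to0$ (Politis and Romano, 1994; Bickel, Götze and van Zwet, 1997). This condition is necessary for every non-normal limit, as the next corollary shows. ∎

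**Corollary 3.2.** In Example 2.1 or 2.2, let Assumption 2.1 hold and let $r_n\{\hat\theta_n-\theta_n\}$ have a non-normal limit $\nu$. If $\mathcal L(r_m\{\hat\theta_n^*-\hat\theta_n\}\mid X)\stackrel{p}{\to}\nu$, then $r_m/r_n\to0$.

**Remark 3.3.** The consistent procedures of Fang and Santos (2019) and Cattaneo, Jansson and Nagasawa (2020) escape our theorems in a different way. They use the whole original sample to compute each replicate, and so fall outside Assumption 2.2. ∎

## 4 The Grenander Estimator

Let $f$ be a positive, continuously differentiable density on $[0,1]$ with $f'<0$, and fix $t\in(0,1)$. Let $\hat f_n$ be the maximum likelihood estimator of a nonincreasing density, computed from the first $n$ terms of an i.i.d. sequence. Let $\hat f_n^*$ be its version under Efron's bootstrap.

Kosorok (2008) proved that the bootstrap law does not converge to the correct limit. Sen, Banerjee and Woodroofe (2010) argued that it has no limit in probability at all. They reduced this to the dependence of two functionals of Brownian motion, and supported that last step by simulation. Theorem 3.2 gives a complete proof.

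**Proposition 4.1.** No subsequence of $\mathcal L(n^{1/3}\{\hat f_n^*(t)-\hat f_n(t)\}\mid X)$ converges in probability to a probability law, random or not.

Sen, Banerjee and Woodroofe also consider resampling from $\hat f_n$. That scheme is outside Assumption 2.2 and is not treated here.

## 5 Conclusion

For i.i.d. data, Efron's bootstrap can be consistent for the law of an estimator only if that law is asymptotically normal. The cause is that a resample leaves out a positive fraction of the observations, and no property of the estimator is involved. Our argument passes to subsequences and gives no rate. A quantitative bound on the distance to normality in terms of the bootstrap error remains to be found.

## Appendix A – Proof of Main Results

Fix $\rho\in(\gamma,1)$ and $q=1-\rho$. We use the following notation, often dropping the index $n$. Every argument also applies along subsequences.

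| Notation | Meaning |
|---|---|
| $[t]_M$ | $\max\{-M,\min\{t,M\}\}$ |
| $\lvert a\rvert$, $\lVert b\rVert_F$, $\lVert b\rVert_{op}$ | Euclidean, Frobenius and operator norms |
| $K(\eta)f$ | the integral of $f$ under a probability kernel $K$ evaluated at $\eta$ |
| $\eta_n$ | $(X_1,\dots,X_N)$, where $X$ is extended to an i.i.d. sequence and $N$ is an independent Poisson variable of mean $n$ |
| $D_xF(\eta)$ | the change in $F$ when the point $x$ is added to $\eta$; $D^j$ is the $j$-fold iterate |

A *resampled statistic* is one that has the form required in Assumption 2.2. Nonrandom affine maps preserve this property.

The configuration $\eta_n$ is a Poisson process with intensity $\mu=nP_n$. We use five published facts about a Poisson process $\eta$ with finite intensity $\mu$. The first four are Theorems 4.4, 18.6, 18.7 and 20.2 of Last and Penrose (2017). The fifth is the modified logarithmic Sobolev inequality of Wu (2000). Functions are bounded and measurable, except that square integrability suffices in (P3).

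**(P1)** With the sum over distinct indices,
$$E\sum_{i_1,\dots,i_j}f(x_{i_1},\dots,x_{i_j},\eta\setminus\{i_1,\dots,i_j\})=\int E f(x_1,\dots,x_j,\eta)\,d\mu^j.$$

**(P2)** $EF^2=\sum_{d\ge0}v_d(F)$, where $v_d(F)=\frac1{d!}\int(ED^dF)^2d\mu^d$.

**(P3)** $\operatorname{Var}F\le E\int(D_xF)^2d\mu=E\sum_i(\Delta_iF)^2$.

**(P4)** For $s\in(0,1)$, let $\zeta_0,\zeta_1,\zeta_2$ be independent Poisson processes with intensities $s\mu$, $(1-s)\mu$, $(1-s)\mu$. Then
$$\operatorname{Cov}(F,G)=\int_0^1E\int D_xF(\zeta_0+\zeta_1)\,D_xG(\zeta_0+\zeta_2)\,d\mu(x)\,ds.$$

**(P5)** With $\operatorname{Ent}(Y)=E[Y\log Y]-EY\log EY$,
$$\operatorname{Ent}(e^F)\le E\Big[e^F\!\int\big(e^{D_xF}D_xF-e^{D_xF}+1\big)d\mu\Big]=E\Big[e^F\sum_i\big(e^{\Delta_iF}-\Delta_iF-1\big)\Big].$$

The equalities in (P3) and (P5) follow from (P1). Lemmas A.1–A.4, proved at the end of this appendix, do not depend on the theorems.

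**Proof of Lemma 2.1.** The product $\prod_{i\in C}(1+\omega_i)$ is $q^{-|C|}$ times the indicator that all of $C$ is removed. Conditionally on that event, $\xi$ is a thinning of $\eta\setminus C$. This gives the first identity in (2), and inclusion–exclusion gives the second. The $\omega_i$ are independent with mean zero and variance $\rho/q$. Their products form an orthogonal basis for functions of the thinning indicators, so (3) is Parseval's identity. ∎

**Proof of Theorem 3.1.** It suffices to show that every subsequence has a further subsequence along which the distance to the normal family tends to zero. Take a shortest closed interval that contains $\hat\theta_n-\theta_n$ with probability at least $1-q/5$. Let $w_n$ be its length and $c_n$ its midpoint. For $r_n>0$ with $r_nw_n\le1$, put
$$T_n=r_n\{\hat\theta_n-\theta_n-c_n\},\qquad S_n=r_n\{\hat\theta_n^*-c_n/\kappa_n-\theta_n-c_n\}.$$
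Then $P(|T_n|\le1/2)\ge1-q/5$, and (4) states that
$$d_K\big(\mathcal L(S_n-T_n\mid X),\mathcal L(T_n/\kappa_n)\big)=o_p(1).\tag{A.1}$$
Lemma A.2 therefore applies with $A=\max\{1,\sup_n\kappa_n^{-1}\}$. So $T_n$ is tight and its limit laws are light tailed.

Suppose first that $w_n>0$ along a subsequence, and take $r_n=1/w_n$. Along a further subsequence, $T_n$ converges in law to some $T$ and $1/\kappa_n\to c\in[0,\infty)$. By (A.1), $\mathcal L(S_n-T_n\mid X)$ converges in probability to the light tailed law of $cT$. Theorem 3.2(ii), applied to the resampled statistic $\hat\theta_n^*-c_n/\kappa_n$, shows that $T$ is normal. It is not constant, since otherwise an interval of length $w_n/2$ would eventually have the required mass. Pólya's theorem then gives convergence in $d_K$.

Otherwise $w_n=0$ along a subsequence. Choose $r_n$ so large that $P(0<|T_n|\le n)\le1/n$. Tightness gives $P(T_n=0)\to1$, so the distance in $d_K$ from $\mathcal L(\hat\theta_n)$ to a point mass tends to zero. ∎

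**Proof of Theorem 3.2.** Put $T_n=r_n\{\hat\theta_n-\theta_n\}$ and $S_n=r_n\{\hat\theta_n^*-\theta_n\}$. For (i), choose $A$ with $\nu((-A,A))>1/2$ and $\beta((-A,A))>1-q/4$, and apply Lemma A.2. For (ii), subtract a constant from $S_n$ so that $\beta$ has mean zero.

*Step 1: A smooth version of $T_n$.* Let $Q_n=R_\rho K_n$ be as in Lemma A.1. For each bounded Lipschitz $f$,
$$Q_n(\eta_n)f=\int f(T_n+s)\,d\beta(s)+o_p(1).\tag{A.2}$$
Hence $\bar Q_n=E\,Q_n(\eta_n)$ converges weakly to $\nu*\beta$, which has all moments by (i). Choose integers $M_n\to\infty$ so slowly that
$$\int|[s]_{M_n}|^j\,d\bar Q_n\le1+\int|s|^j\,d(\nu*\beta)\qquad\text{for all }j\le M_n.$$
Replace $K_n$ by its image under $s\mapsto[s]_{M_n}$. Then (A.2) still holds, and $\sup_n\int|s|^jd\bar Q_n<\infty$ for each $j$.

For every configuration $\eta$, define
$$m_j(\eta)=\int s^j\,Q_n(\eta)(ds),\qquad\tau=m_1,\qquad\varepsilon_j=m_j-G_j(\tau),$$
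where $G_j$ is the polynomial $G_j(t)=\int(t+s)^jd\beta(s)$. Apply (A.2) to $f(s)=[s]_M^j$ and let $M\to\infty$. The moment bounds and the tightness of $T_n$ give $m_j(\eta_n)=G_j(T_n)+o_p(1)$. In particular,
$$\tau(\eta_n)=T_n+o_p(1),\qquad\varepsilon_j(\eta_n)=o_p(1).$$
By Jensen's inequality and the moment bounds, each $m_j$ is smooth in the sense of Lemma A.3. That lemma shows that $\varepsilon_j$ is smooth and that
$$\sum_{|B|\le2}\{\Delta_B\varepsilon_j(\eta_n)\}^2=o_p(1).\tag{A.3}$$

Write $\eta=\eta_n$. Put $a_i=\Delta_i\tau(\eta)$, $b_{ij}=\Delta_{ij}\tau(\eta)$ for $i\ne j$, and $b_{ii}=0$. By (3) and Jensen's inequality, $|a|^2+\|b\|_F^2$ is at most a constant times $m_2(\eta)$. Therefore
$$|a|+\|b\|_F\ \text{ is bounded in }L^p\text{ for every }p<\infty.\tag{A.4}$$

*Step 2: The change of measure.* For $\lambda\ne0$ and an integer $J$, let
$$p(s)=\Big(\int e^{\lambda u}d\beta(u)\Big)^{-1}\sum_{l=0}^{2J}\frac{(\lambda s)^l}{l!},\qquad\Psi(t)=\int p(t+s)\,d\beta(s).$$
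Taylor polynomials of the exponential of even degree are positive, so $p>0$. Since $\beta$ is light tailed, dominated convergence shows that $\Psi(t)\to e^{\lambda t}$ as $J\to\infty$, locally uniformly and together with its first two derivatives.

Hold $\eta$ fixed and define
$$H(\xi)=\int p(s-\tau(\eta))\,K_n(\xi)(ds)\ge0,\qquad V(C)=R_\rho H(\eta\setminus C).$$
Expand $p(s-\tau(\eta))=\sum_jc_js^j$. The coefficients $c_j$ are $O_p(1)$ and do not depend on $C$. With $\delta_C=\tau(\eta\setminus C)-\tau(\eta)$, we obtain
$$V(C)=\sum_jc_jm_j(\eta\setminus C)=\Psi(\delta_C)+\sum_jc_j\varepsilon_j(\eta\setminus C).\tag{A.5}$$
For fixed $\lambda$ and $J$, (A.3) shows that the last sum is $o_p(1)$ uniformly over $|C|\le2$. It also shows that the vector of its first differences and the matrix of its second differences are $o_p(1)$ in Euclidean and Frobenius norm.

*Step 3: Deleting one or two points has a negligible effect.* Let $\delta=\max_{|C|\le2}|\delta_C|$, which is $O_p(1)$ by (A.4). Since $H\ge0$ and $0\le1+\omega_i\le1/q$, identity (2) gives $V(C)\le q^{-2}V(\emptyset)$ for $|C|\le2$. By (A.5),
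$$\max_{|C|\le2}\Psi(\delta_C)\le q^{-2}\Psi(0)+o_p(1).$$
Given $R$ and $\lambda$, choose $J$ so that $|\Psi(t)-e^{\lambda t}|\le1$ on $[-R,R]$. Outside an event of vanishing probability, $\delta\le R$ then implies $e^{\lambda\delta_C}\le4q^{-2}$ for all $|C|\le2$. Using both signs of $\lambda$,
$$P\big(|\lambda|^{-1}\log(4q^{-2})<\delta\le R\big)\to0.$$
As $R$ and $|\lambda|$ are arbitrary, $\delta=o_p(1)$. Note that $\delta_{\{i\}}=a_i$ and $\delta_{\{i,j\}}=a_i+a_j+b_{ij}$. Hence $|a_i|\le\delta$ and $|b_{ij}|\le3\delta$.

*Step 4: The second differences vanish in operator norm.* For a unit vector $v\in\mathbf R^N$, put $\Omega=\sum_iv_i\omega_i$. Since $H\ge0$, the Cauchy–Schwarz inequality gives
$$(E_\eta[H\Omega])^2\le E_\eta[H]\,E_\eta[H\Omega^2].$$
Write $V_i$ and $V_{ij}$ for $\Delta_iR_\rho H(\eta)$ and $\Delta_{ij}R_\rho H(\eta)$. By (2) and $|\omega_i|\le1/q$,
$$\Big(\sum_iv_iV_i\Big)^2\le V(\emptyset)\Big\{\sum_{i\ne j}v_iv_jV_{ij}+q^{-2}V(\emptyset)\Big\}.\tag{A.6}$$

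On $\{\delta\le1\}$, Taylor's theorem gives, with constants depending only on $\Psi$,
$$\begin{aligned}
\Psi(a_i)-\Psi(0)&=\Psi'(0)a_i+O(\delta|a_i|),\\
\Psi(a_i+a_j+b_{ij})-\Psi(a_i+a_j)&=\Psi'(0)b_{ij}+O(\delta|b_{ij}|),\\
\Psi(a_i+a_j)-\Psi(a_i)-\Psi(a_j)+\Psi(0)&=\Psi''(0)a_ia_j+O(\delta|a_ia_j|).
\end{aligned}$$
By (A.4) and Step 3, the remainders are $o_p(1)$ in Euclidean or Frobenius norm. Also $\sum_iv_i^2a_i^2\le\delta^2$. Thus (A.5) yields $V(\emptyset)=\Psi(0)+o_p(1)$ and, uniformly in $v$,
$$\sum_iv_iV_i=\Psi'(0)\,v^\top a+o_p(1),\qquad\sum_{i\ne j}v_iv_jV_{ij}=\Psi'(0)\,v^\top bv+\Psi''(0)(v^\top a)^2+o_p(1).$$
Substitute in (A.6) and divide by $\Psi(0)^2$. Uniformly in $v$,
$$-(\log\Psi)'(0)\,v^\top bv\le q^{-2}+|(\log\Psi)''(0)|\,|a|^2+o_p(1).$$
Choose $J$ so large that $(\log\Psi)'(0)/\lambda\ge1/2$ and $|(\log\Psi)''(0)|\le1$. Since $b$ is symmetric, using both signs of $\lambda$ gives
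$$\|b\|_{op}\le\frac{2}{|\lambda|}\big(q^{-2}+|a|^2\big)+o_p(1).$$
As $|a|=O_p(1)$ and $\lambda$ is arbitrary, $\|b\|_{op}=o_p(1)$.

*Step 5: Normality.* By (A.4) and Steps 3 and 4, Lemma A.4 applies to $\tau$. Moreover, $\tau(\eta_n)$ converges in law to $\nu$ and is bounded in every $L^p$. If $\nu$ has mean $m$ and variance $\sigma^2$, it follows that
$$\int(x-m)e^{\mathrm itx}d\nu(x)=\mathrm it\sigma^2\int e^{\mathrm itx}d\nu(x)\qquad\text{for all }t.$$
The characteristic function $\varphi$ of $\nu$ therefore satisfies $\varphi'(t)=(\mathrm im-\sigma^2t)\varphi(t)$. Hence $\nu=N(m,\sigma^2)$. ∎

**Proof of Corollary 3.1.** For each continuous linear functional $\ell$, apply Theorem 3.2 to $\ell(\hat\theta_n)$ and $\ell(\hat\theta_n^*)$. It shows that $\ell(\mathbb G)$ is normal. ∎

**Proof of Corollary 3.2.** Otherwise $r_n/r_m\to c\in[0,\infty)$ along a subsequence. Theorem 3.2 then applies with $\beta$ the image of $\nu$ under $x\mapsto cx$. This law is light tailed by part (i), so $\nu$ is normal by part (ii), a contradiction. ∎

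**Lemma A.1.** Let $S_n$ be a resampled statistic. There are probability kernels $K_n$ from configurations to $\mathbf R$ such that $Q_n=R_\rho K_n$ satisfies, for each bounded measurable $f$,
$$Q_n(\eta_n)f=E[f(S_n)\mid X]+o_p(1).$$

**Proof.** The exceptional event in Assumption 2.2 has conditional probability $o_p(1)$, so we may ignore it. Write $k=k_n$. If $\xi$ has at least $k$ points, let $K_n(\xi)$ be the law of $g_n$ evaluated at $U$ and at $k$ points drawn from $\xi$ in order and without replacement. Otherwise let $K_n(\xi)$ be the point mass at zero.

Assume $|f|\le1$. For $j\ge k$, the variable $W_j=K_n(X_1,\dots,X_j)f$ is a U-statistic of order $k$ with a kernel bounded by one, and $W_n=E[f(S_n)\mid X]$. The $W_j$ form a reverse martingale. Hoeffding's (1948) decomposition gives
$$\operatorname{Var}W_j=\sum_{d=1}^k\sigma_d^2\binom kd\Big/\binom jd,\qquad\sum_d\sigma_d^2\le1.$$
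For $j\ge\rho n$, it follows that
$$E(W_j-W_{j+1})^2=\sum_{d=1}^k\sigma_d^2\frac{\binom kd}{\binom jd}\frac{d}{j+1}\le\frac{\max_d d(\gamma/\rho)^d}{\rho n}.$$
The increments are orthogonal, so $E[(W_N-W_n)^21\{N\ge\rho n\}]=O(E|N-n|/n)=o(1)$. Also $P(N<\rho n)\to0$.

Finally, condition on the thinning $\xi$ of $\eta_n$ having at least $k$ points. Drawing $k$ points from $\xi$ is then equivalent to drawing them from $\eta_n$. Hence $E|Q_n(\eta_n)f-K_n(\eta_n)f|$ is at most twice the probability that a Poisson variable of mean $\rho n$ is below $k\le\gamma n$. This tends to zero. ∎

**Lemma A.2.** Let $T_n$ be a real statistic, $S_n$ a resampled statistic and $A<\infty$. Suppose $P(|T_n|\le A)\ge1/2$ for large $n$, and $P(|S_n-T_n|>A\mid X)\le q/4$ with probability tending to one. Then $T_n$ is tight and all its limit laws are light tailed.

**Proof.** It suffices to prove that, for every $\lambda>0$,
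$$\sup_{M\in\mathbf N}\limsup_{n\to\infty}E\,e^{\lambda|[T_n]_M|}<\infty.\tag{A.7}$$
Fix $M$. With $Q_n$ from Lemma A.1, define
$$F_y(\eta)=Q_n(\eta)((y,\infty)),\quad\chi(u)=\min\{1,\max\{0,3u-1\}\},\quad Z(\eta)=-M+\int_{-M}^M\chi(F_y(\eta))\,dy.$$
Then $|Z|\le M$. By (3), $\sum_i(\Delta_iF_y)^2\le1/q$. Writing $\Delta Z=(\Delta_iZ)_i$, Minkowski's inequality gives $|\Delta Z|\le6M/\sqrt q$ for every configuration.

Apply Lemma A.1 to the indicators of $(j,\infty)$ for the integers $|j|\le M$, and use monotonicity in $y$. On an event $\mathcal E_n$ of probability tending to one, all $y\in[-M,M]$ satisfy
$$1-F_y(\eta_n)\le q/3\ \text{ if }y<T_n-A-1,\qquad F_y(\eta_n)\le q/3\ \text{ if }y>T_n+A+1.$$
By (2), $Q_n(\eta_n\setminus\{i\})\le Q_n(\eta_n)/q$ as measures. So the same bounds hold for each $\eta_n\setminus\{i\}$, with $1/3$ in place of $q/3$. For all these configurations, $\chi(F_y)=1\{y<T_n\}$ whenever $|y-T_n|>A+1$. Hence, on $\mathcal E_n$,
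$$|Z-[T_n]_M|\le A+1,\qquad|\Delta Z|\le C_0\equiv6(A+1)/\sqrt q.\tag{A.8}$$
The constant $C_0$ does not depend on $M$.

By (P5) and $e^x-x-1\le x^2e^{|x|}/2$,
$$\operatorname{Ent}(e^{\lambda Z})\le\frac{\lambda^2}{2}E\big[e^{\lambda Z}|\Delta Z|^2e^{|\lambda||\Delta Z|}\big]\le\frac{\lambda^2}{2}\big\{C_0^2e^{|\lambda|C_0}+o(1)\big\}Ee^{\lambda Z}.$$
The $o(1)$ term is uniform for bounded $\lambda$, because $Z$ and $|\Delta Z|$ are bounded uniformly in $n$. We now use Herbst's argument. For $\Lambda(\lambda)=\log Ee^{\lambda(Z-EZ)}$, we have $\operatorname{Ent}(e^{\lambda Z})/Ee^{\lambda Z}=\lambda^2(\Lambda(\lambda)/\lambda)'$. Integrating from zero gives, for all real $\lambda$,
$$\limsup_{n\to\infty}\Lambda(\lambda)\le\tfrac12\lambda^2C_0^2e^{|\lambda|C_0}.\tag{A.9}$$

By (A.8), $P(|Z|\le2A+1)\ge1/3$ for large $n$. Thus $e^{|EZ|-2A-1}\le3Ee^{|Z-EZ|}$, and (A.9) bounds $\limsup_n|EZ|$ independently of $M$. Finally,
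$$Ee^{\lambda|[T_n]_M|}\le e^{\lambda(A+1+|EZ|)}Ee^{\lambda|Z-EZ|}+e^{\lambda M}P(\mathcal E_n^c),$$
which proves (A.7). ∎

**Lemma A.3.** Call a sequence $F_n$ *smooth* if $F_n=R_{\rho'}h_n$ for a fixed $\rho'\in(0,1)$, where each $h_n$ is bounded and measurable and, for a $\rho'$-thinning $\xi_n$ of $\eta_n$, $\sup_nE|h_n(\xi_n)|^p<\infty$ for all $p<\infty$. Then:

(i) constants, and sums and products of smooth sequences, are smooth;

(ii) if $F_n$ is smooth and $F_n(\eta_n)=o_p(1)$, then $E\sum_{|B|=j}\{\Delta_BF_n(\eta_n)\}^2\to0$ for each $j$.

**Proof.** (i) Constants are clearly smooth. Let $F=R_{\rho_1}h_1$ and $G=R_{\rho_2}h_2$, and let $\xi_1,\xi_2$ be independent thinnings of a given $\eta$ with these parameters. The points kept by at least one of them form a $\rho'$-thinning $\xi$, where $1-\rho'=(1-\rho_1)(1-\rho_2)>0$. The conditional law of $(\xi_1,\xi_2)$ given $\xi$ does not depend on $\eta$. Hence $FG=R_{\rho'}h$ for $h(\xi)=E[h_1(\xi_1)h_2(\xi_2)\mid\xi]$. The moment bounds follow from the inequalities of Jensen and Hölder. Sums are treated in the same way.

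(ii) Let $e_j$ be the expectation in the statement. By (3), each $e_j$ is bounded in $n$. Applying (P1), and then (P2) to $D^jF_n$, gives
$$e_j=\frac1{j!}\int E(D^jF_n)^2d\mu^j=\sum_{d\ge j}\binom djv_d(F_n).$$
Split this sum at an integer $d_0>j$ to obtain
$$e_j\le\binom{d_0}{j}EF_n^2+\frac{j+1}{d_0-j}\,e_{j+1}.$$
Since $F_n(\eta_n)$ is $o_p(1)$ and bounded in $L^4$, we have $EF_n^2\to0$. Let $n\to\infty$ and then $d_0\to\infty$. ∎

**Lemma A.4.** For each $n$, let $\tau$ be a bounded measurable function of $\eta_n$. Let $a_i=\Delta_i\tau$, $b_{ij}=\Delta_{ij}\tau$ for $i\ne j$, and $b_{ii}=0$. Suppose $Y=|a|+\|b\|_F$ is bounded in $L^6$ and $\epsilon=\max_i|a_i|+\|b\|_{op}=o_p(1)$. Then, for each real $t$,
$$E[(\tau-E\tau)e^{\mathrm it\tau}]-\mathrm it\operatorname{Var}(\tau)\,Ee^{\mathrm it\tau}\to0.$$

**Proof.** Fix $s\in(0,1)$ and take $\zeta_0,\zeta_1,\zeta_2$ as in (P4). Unprimed quantities are evaluated at $\eta=\zeta_0+\zeta_1$, and primed ones at $\eta'=\zeta_0+\zeta_2$. Both configurations have the law of $\eta_n$. Put
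$$\Gamma_s=s^{-1}\sum_{i\in\zeta_0}a_ia_i'.$$
Deleting a point $j\ne i$ of $\eta$ changes $a_i$ to $a_i+b_{ij}$. Therefore, with sums over $i\in\zeta_0$,
$$s\Delta_j\Gamma_s=\begin{cases}\sum_ib_{ij}a_i'&j\in\zeta_1,\\ \sum_ia_ib'_{ij}&j\in\zeta_2,\\ -a_ja_j'+\sum_i\big(b_{ij}a_i'+a_ib_{ij}'+b_{ij}b_{ij}'\big)&j\in\zeta_0.\end{cases}$$
Each column of $b$ has norm at most $\|b\|_{op}$, so $\sum_j(\sum_ib_{ij}b'_{ij})^2\le\|b\|_{op}^2\|b'\|_F^2$. The other terms are bounded directly by the operator norms and by $\max_j|a_j|$. Thus, for an absolute constant $C$,
$$\sum_j(s\Delta_j\Gamma_s)^2\le C(\epsilon+\epsilon')^2(Y+Y')^2.$$
The right side is $o_p(1)$, and it is uniformly integrable because $\epsilon\le Y$. Apply (P3) to $(\zeta_0,\zeta_1,\zeta_2)$, regarded as one Poisson process on three copies of the sample space. This gives $\operatorname{Var}\Gamma_s\to0$.

Let $F=e^{\mathrm it\tau}$. By (P4), and by (P1) applied to $\zeta_0$,
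$$\operatorname{Var}\tau=\int_0^1E\Gamma_s\,ds,\qquad E[(\tau-E\tau)F]=\int_0^1c_n(s)\,ds,$$
where
$$c_n(s)=E\int D_xF(\eta)D_x\tau(\eta')\,d\mu=s^{-1}E\Big[F\sum_{i\in\zeta_0}(e^{\mathrm ita_i}-1)a_i'\Big].$$
The second expression for $c_n(s)$ gives
$$|c_n(s)-\mathrm itE[F\Gamma_s]|\le\frac{t^2}{2s}E[\epsilon YY']\to0.$$
Since $\operatorname{Var}\Gamma_s\to0$, we conclude that $c_n(s)-\mathrm it\,EF\,E\Gamma_s\to0$ for every $s$. The first expression and the Cauchy–Schwarz inequality give $|c_n(s)|\le|t|E|a|^2$, and likewise $|E\Gamma_s|\le E|a|^2$. Dominated convergence in $s$ completes the proof. ∎

## Appendix B – Results for the Counterexample and Section 4

**Proof of Proposition 3.1.** In this proof let $q=e^{-1}$ and $\rho=1-q$. Put $s_j=(q^j-q)/\rho$, so that $s_0=1$ and $|s_j|\le1$ for all $j$. For integers $k\ge0$, with $0^0=1$, define
$$f_k(x)=\frac1\pi\sum_{j\ge0}2^{-j}s_j^k\operatorname{Im}(x-\mathrm i)^{-j-1}.$$
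The term $j=0$ is the standard Cauchy density. For $j\ge1$, the function $(x-\mathrm i)^{-j-1}$ has integral zero and modulus at most $(1+x^2)^{-1}$. Hence $f_k$ is a probability density. If $L$ is binomial with parameters $(N,\rho)$, then $Es_j^L=q^{jN}$. Summing the geometric series gives
$$Ef_L(x)=\frac1\pi\operatorname{Im}\frac1{x-q^N/2-\mathrm i},\tag{B.1}$$
which is the Cauchy density centered at $q^N/2$.

For $x\in(0,1)^n$, let $\ell(x)$ count the distinct coordinates that are at most $1/n$. If $x$ has no ties, set $\hat\theta_n(x)=q^{\ell(x)}/2$. Otherwise let $\hat\theta_n(x)$ be the $x_1$-quantile of $f_{\ell(x)}$. The original sample has no ties almost surely, and $\ell(X)$ converges in law to a Poisson variable of mean one. This gives the sampling limit.

Now condition on $X$, with $\ell(X)=N$ for a fixed $N$. The resample $X^*$ has ties with probability tending to one. With probability at least $1-N/n$, the count $\ell(X^*)$ equals the same count computed from $X_2^*,\dots,X_n^*$. That count is independent of $X_1^*$ and converges in law to the binomial law with parameters $(N,\rho)$. The conditional law of $X_1^*$ is within $o_p(1)$ of the uniform law in $d_K$. The claim follows from (B.1) and the tightness of $\ell(X)$. ∎

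**Proof of Proposition 4.1.** Let $T_n=n^{1/3}\{\hat f_n(t)-f(t)\}$ and $S_n=n^{1/3}\{\hat f_n^*(t)-f(t)\}$. Put $c=|4f(t)f'(t)|^{1/3}$, and let $\mathbb C$ have Chernoff's distribution. We use three known facts:

- $T_n$ converges in law to $c\,\mathbb C$ (Prakasa Rao, 1969).
- $S_n$ converges unconditionally in law to $2^{1/3}c\,\mathbb C$ (Kosorok, 2008, proof of Theorem 2.1).
- The logarithm of the density of $\mathbb C$ is asymptotic to $-\frac23|x|^3$ as $|x|\to\infty$ (Groeneboom, 1989).

In particular, $\mathbb C$ is light tailed and not normal.

Suppose $\mathcal L(S_n-T_n\mid X)\stackrel{p}{\to}\beta$ along a subsequence. Convergence is almost sure along a further subsequence. Each term is a symmetric function of $X_1,\dots,X_n$, so the Hewitt–Savage law shows that $\beta$ is nonrandom. It is then also the unconditional limit of $S_n-T_n$. Hence $\beta=\mathcal L(S-T)$ for a subsequential joint limit $(S,T)$ of $(S_n,T_n)$. Both $S$ and $T$ are light tailed, so $\beta$ is light tailed by the Cauchy–Schwarz inequality. Theorem 3.2(ii) now implies that $\mathbb C$ is normal, a contradiction. ∎
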